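\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\gS}{g_{\mathbb{S}^2}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the collapse of highly relativistic boson stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein-Klein-Gordon system in $3+1$ dimensions near its nodeless standing waves, the mini-boson stars. We prove that every such star with large central amplitude forms a black hole under arbitrarily small smooth perturbations. The collapsing radial directions contain an open half-space, the time spent near the star is logarithmic in the size of the perturbation, and the mass of the black hole stays bounded below as the perturbation tends to zero. In particular, these stars lie on the boundary of the open set of data, without symmetry, that form trapped surfaces.
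\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the Einstein-Klein-Gordon system in $3+1$ dimensions,
\begin{equation}\label{EKG}
\mathrm{Ric}_{\alpha\beta}=2\Re(\partial_\alpha\phi\,\overline{\partial_\beta\phi})+|\phi|^2g_{\alpha\beta},\qquad \square_g\phi=\phi,
\end{equation}
for a Lorentzian metric $g$ and a complex scalar field $\phi$ of unit mass.

A basic problem is to decide what becomes of small perturbations of the equilibria of \eqref{EKG}. For Minkowski space and localized perturbations the answer is dispersion. This was proved, for a real field, first for a wave-Klein-Gordon model and then for the full system, by LeFloch-Ma \cite{LM1,LM2} and Wang \cite{Wa} for restricted data and by Ionescu-Pausader \cite{IP1,IP2} for general decaying data.

Because the field is massive, it can also be bound by its own gravity. The resulting equilibria are the \emph{boson stars}, found numerically by Kaup \cite{Ka} and Ruffini-Bonazzola \cite{RB} and constructed rigorously by Bizo\'n-Wasserman \cite{BW}. Their dynamics has mainly been studied numerically. The nodeless stars acquire a growing mode when the central amplitude passes the value of maximal mass \cite{GW,LP}. Seidel-Suen \cite{SS} observed that suitably perturbed unstable stars collapse to black holes, and Hawley-Choptuik \cite{HC} found unstable stars at the threshold of black hole formation.

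The closest rigorous results concern other matter models. Had\v zi\'c-Lin-Rein \cite{HLR} proved that strongly relativistic Einstein-Vlasov and Einstein-Euler equilibria have growing modes, and described the expectation that some of their perturbations collapse. Hao-Miao \cite{HM} proved nonlinear instability of dense stars in the hard phase model. Such theorems show that solutions leave a small neighborhood of the star, but do not say where they go. Theorems on the formation of trapped surfaces, such as those of Christodoulou \cite{Ch91,Ch09} or, for a massive field, Yu \cite{Yu}, start from specially concentrated data and do not apply to arbitrarily small smooth perturbations of a given equilibrium.

Here we follow the instability all the way from the linear regime to a trapped surface, for all nodeless boson stars of large central amplitude. To our knowledge this is the first proof that a boson star collapses under arbitrarily small smooth perturbations.

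\subsection{The main theorem}
For spherically symmetric solutions we use polar-areal coordinates,
\begin{equation}\label{metric}
g=-NS\,dt^2+(S/N)\,dr^2+r^2\gS,\qquad N/S=1-2m/r,
\end{equation}
where $m$ is the Hawking mass. We identify functions of $r$ with radial functions on $\R^3$. The system \eqref{EKG} reduces (see \cite[Section 2]{BW}) to
\begin{equation}\label{red1}
\partial_t\phi=N\Pi,\qquad \partial_t\Pi=\operatorname{div}(N\nabla\phi)-S\phi,
\end{equation}
\begin{equation}\label{red2}
S=S_\infty\exp\Big(-\int_r^\infty\rho\,(|\Pi|^2+|\partial_r\phi|^2)\,d\rho\Big),\qquad N=\frac1r\int_0^rS\,(1-\rho^2|\phi|^2)\,d\rho .
\end{equation}
The constant $S_\infty>0$ fixes the unit of time. Any smooth decaying radial pair $(\phi,\Pi)$ with $N>0$ defines a solution of the Einstein constraint equations.

\begin{definition}\label{star}
A \emph{boson star} is a smooth solution $\phi=e^{i\omega t}R(r)$, $N=N_*(r)>0$, $S=S_*(r)$ of \eqref{red1}--\eqref{red2} such that $0<\omega<S_\infty$, $R>0$, and $R$ decays exponentially together with its derivatives.
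\end{definition}

By \cite[Theorem 2.1 and Proposition 6.1]{BW} there is a boson star for every value $\omega/N_*(0)>1$. Lemma \ref{exist} below shows that $R(0)\to\infty$ as $\omega/N_*(0)\to\infty$.

For integers $s\geq3$ let $\HH^s=H^{s+1}_{rad}(\R^3;\mathbb C)\times H^s_{rad}(\R^3;\mathbb C)$, regarded as a real Hilbert space with norm $\|\cdot\|_s$, and let $\HH^\infty=\bigcap_s\HH^s$. In terms of $U=e^{-i\omega t}(\phi,\Pi)$ the system \eqref{red1}--\eqref{red2} takes the form
\begin{equation}\label{flow}
\partial_tU=\mathcal X(U),
\end{equation}
and the star is an equilibrium $U_*$.

\begin{theorem}\label{main}
There is $b_0$ such that, for every boson star with $R(0)\geq b_0$, there are a number $\gamma$ with $1.7\,\omega R(0)<\gamma<2\,\omega R(0)$, a radius $r_0>0$, and a nonzero continuous linear functional $\ell:\HH^3\to\R$ with the following properties.

(i) The equation \eqref{flow} has a smooth solution $U^\infty$, defined for all sufficiently negative $t$, with $\|U^\infty(t)-U_*\|_s=O(e^{\gamma t})$ as $t\to-\infty$ for every $s$. Its maximal future development contains a trapped sphere of area radius $r_0$.

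(ii) Let $\Psi\in\HH^\infty$ and $\ell(\Psi)>0$. For all sufficiently small $\eps>0$ the maximal future development of the data $U_*+\eps\Psi$ contains a trapped sphere of area radius at least $r_0/2$.

(iii) Let $U^\eps$ be the solution with the data in (ii), and let $T_\eps=-\gamma^{-1}\log(\eps\ell(\Psi))$. For every $s$ there is $t_s$ such that $U^\eps$ is defined on $[0,T_\eps+t_s]$ for small $\eps$, and
\[
\lim_{\eps\to0}\|U^\eps(T_\eps+t)-U^\infty(t)\|_s=0\qquad\text{for all }t\leq t_s .
\]
\end{theorem}

\begin{corollary}\label{cor}
Assume that $R(0)\geq b_0$.

(i) If $\Psi$ is smooth and compactly supported, $\ell(\Psi)>0$, and $\eps>0$ is small, then the development of $U_*+\eps\Psi$ has a nonempty black hole region, complete future null infinity, and final Bondi mass at least $r_0/4$.

(ii) Consider all smooth initial data for \eqref{EKG} on $\R^3$, without symmetry, with the $C^\infty_{loc}$ topology. The star lies on the boundary of the open set of data whose future development contains a closed trapped surface.
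\end{corollary}

\begin{remark}
(i) The star is fixed before $\eps\to0$, and the perturbation is small in every Sobolev norm. The logarithmic lifetime and the mass gap are the two features associated with Type I critical collapse in \cite{HC}. We do not claim that $\gamma$ is the only unstable eigenvalue.

(ii) The constant $b_0$ comes from a compactness argument, so the theorem does not reach the stars just beyond the maximal mass. We do not determine the fate of perturbations with $\ell(\Psi)\leq0$. The radius $r_0$ depends on the star, and we do not determine how much of the star is eventually absorbed.
\end{remark}

\subsection{Overview of the proof}
Choose the unit of time so that $\omega R(0)=1$, and let $x$ be the tortoise coordinate of the star. When $R(0)$ is large, the star consists of a \emph{core} of bounded length in $x$, followed by a long \emph{plateau}. On the plateau it is locally close, after rescaling, to the singular static solution
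\begin{equation}\label{sing}
g=e^{2ax}\big[2a^2(-dt^2+dx^2)+\gS\big],\qquad \chi=at
\end{equation}
of the Einstein equations with a real massless field $\chi$. The parameter $a=\omega R$ decreases slowly from $1$ to $0$. Perturbations of \eqref{sing} proportional to $e^{\gamma t-qx}$ obey the dispersion relation $\gamma^2=q^2-2aq+4a^2$.

We have no control of the large-amplitude evolution in the core. The main idea is that none is needed. We prove that the largest growth rate satisfies $3-o(1)\leq\gamma^2\leq 11/3+o(1)$. Since $\gamma<2$, on part of the plateau the tail of the growing mode decays at a rate $q<\gamma$. The level sets of $e^{\gamma t-qx}$ are then \emph{spacelike}, so this tail becomes large before any signal from the nonlinear core can reach it. There the solution is nearly a function of $\gamma t-qx$ alone. It is therefore nearly self-similar, and is governed by a planar ODE whose orbit enters the trapped region.

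To justify this we construct the unstable manifold as a power series in $e^{\gamma t-qx}$, with bounds that are uniform in the star. On such series the wave operator acts as the elliptic operator $\partial_x^2-n^2\gamma^2$, so the quasilinear terms cause no loss of derivatives.

Several ingredients come from earlier work. The solution \eqref{sing} is the stiff case of the singular sphere of Misner-Zapolsky \cite{MZ}, and the core is a static solution of the type studied by Wyman \cite{Wy}. The use of a singular self-similar limit to find unstable directions follows \cite{HLR}. The symmetric form of the pulsation equations is a version of that in \cite{GW}, and the convexity argument is due to Laval-Mercier-Pellat \cite{LMP}. Expansions in powers of a growing mode appear in \cite{CFL,DM,Gr}. Self-similar scalar fields of the kind used in section \ref{trap} were studied by Christodoulou \cite{Ch94} and Brady \cite{Br}.

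\subsection{Organization}
Section \ref{setup} reduces Theorem \ref{main} to a proposition about the unstable manifold. Section \ref{lemmas} describes the stars for large $R(0)$. Section \ref{energy} produces the growing mode, and section \ref{elliptic} contains the uniform resolvent bounds. We construct $U^\infty$ in section \ref{ancient} and find the trapped sphere in section \ref{trap}.

\section{The equations and the main proposition}\label{setup}

\subsection{The Cauchy problem}
In this subsection the star is fixed.

\begin{lemma}\label{lwp}
(i) The map $U\mapsto(S,N)$ is smooth from $\HH^s$ to the space of pairs with $S,N\in L^\infty$, $\nabla S\in H^s$, $\nabla N\in H^{s+1}$. In particular $\mathcal X:\HH^{s+1}\to\HH^s$ is smooth.

(ii) Data in $\HH^\infty$ give a unique solution of \eqref{flow}, which continues in $\HH^\infty$ as long as it is bounded in $\HH^3$. If $U$ is a solution and $\|U-U_*\|_s\leq1$, $\|\widetilde U-U_*\|_{s+1}\leq1$ on $[t_0,t]$, then
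\begin{equation}\label{stab}
\|(U-\widetilde U)(t)\|_s\leq C_se^{C_s(t-t_0)}\|(U-\widetilde U)(t_0)\|_s+C_s\int_{t_0}^te^{C_s(t-t')}\|\partial_t\widetilde U-\mathcal X(\widetilde U)\|_s\,dt'.
\end{equation}
\end{lemma}

\begin{proof}
With $y\in\R^3$ and $\mathfrak e=|\Pi|^2+|\nabla\phi|^2$, the formulas \eqref{red2} give
\[
\nabla\log S=y\,\mathfrak e,\qquad \nabla N=\nabla\Delta^{-1}\big[S(\mathfrak e+|\phi|^2)\big]-yS|\phi|^2 .
\]
The factors $y$ are absorbed by the radial inequality $\||y|f\|_{L^\infty}\leq C\|f\|_{H^1}$, and the expression in brackets belongs to $L^1\cap H^s$. This proves (i), with tame bounds. The system \eqref{red1} is symmetric hyperbolic in $(\phi,\nabla\phi,\Pi)$, and by (i) its coefficients lose no derivatives. Part (ii) follows from the usual energy method.
\end{proof}

We use two standard facts \cite{CBG,Ri}. First, smooth data have a unique maximal globally hyperbolic development. It is the maximal development of each of its spacelike Cauchy hypersurfaces, and contains every development of an open subset of such a hypersurface. Second, Cauchy stability holds: on a compact part of the development the metric depends continuously, in $C^2$, on the data in a fixed Sobolev norm on a compact set. The comparison of the two spacetimes respects spherical symmetry when both data have it.

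\subsection{A first order system}
Unless stated otherwise we normalize $\omega R(0)=1$. Let $x=\int_0^rd\rho/N_*$, denote $\partial_x$ by a prime, and set
\begin{equation}\label{coef}
\Omega^2=N_*S_*,\qquad c=\frac{r'}{r},\qquad \nu=\frac{\Omega'}{\Omega},\qquad k=\frac{S_*}{N_*}-1,\qquad a=\omega R .
\end{equation}
Thus $\Omega^2=(1+k)c^2r^2$. For a general solution we write $N=N_*e^\xi$ and $S/N=(1+k)e^\zeta$, so that
\begin{equation}\label{metric2}
g=\Omega^2e^\zeta(-e^{2\xi}dt^2+dx^2)+r^2\gS .
\end{equation}
The $tr$ component of the Einstein equations is
\begin{equation}\label{mom}
\partial_t\log(S/N)=2rNJ,\qquad J=\Re(\overline\Pi\,\partial_r\phi).
\end{equation}
In the unknowns $F=e^{-i\omega t}\phi$, $\Phi=F'$, $P=N_*e^{-i\omega t}\Pi$, and $Z=c\zeta$ we obtain
\begin{equation}\label{sys}
\begin{aligned}
e^{-\xi}(\partial_t+i\omega)\Phi&=P'+\xi'P,& e^{-\xi}\partial_tZ&=2\Re(\overline P\Phi),\\
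e^{-\xi}(\partial_t+i\omega)P&=\Phi'+2c\Phi+\xi'\Phi-\Omega^2e^\zeta F,\qquad& e^{-\xi}(\partial_t+i\omega)F&=P,
\end{aligned}
\end{equation}
where $\xi$ is determined by the equation $\partial_r(rN)=S(1-r^2|\phi|^2)$, that is,
\begin{equation}\label{xi}
\xi'=(1+k)c\,(e^\zeta-1)-c^{-1}\Omega^2(e^\zeta|F|^2-R^2),\qquad \xi(t,\infty)=0 .
\end{equation}
The star corresponds to $(\Phi,P,Z,F)=(R',ia,0,R)$. We denote the deviation from it by $V=(\dot\Phi,\dot P,Z,\dot F)$. The linearized system is
\begin{equation}\label{lin}
\begin{split}
\partial_t\dot\Phi&=\dot P'+ia\dot\xi'-i\omega\dot\Phi+i\omega R'\dot\xi,\\
\partial_t\dot P&=\dot\Phi'+2c\dot\Phi+R'\dot\xi'-\Omega^2\dot F-c^{-1}\Omega^2RZ-i\omega\dot P-\omega a\dot\xi,\\
\partial_tZ&=2a\Im\dot\Phi+2R'\Re\dot P,\qquad\qquad \partial_t\dot F=\dot P-i\omega\dot F+ia\dot\xi,\\
\dot\xi'&=(1+k-c^{-2}\Omega^2R^2)Z-2c^{-1}\Omega^2R\Re\dot F,\qquad \dot\xi(t,\infty)=0 .
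\end{split}
\end{equation}
We abbreviate it as $\partial_tV=(\mathcal A+\mathcal B)V$, with $\mathcal AV=(\dot P',\dot\Phi'+2\dot\Phi/x,0,0)$.

\subsection{The main proposition}
Let $L=D\mathcal X(U_*)$.

\begin{proposition}\label{mainprop}
If $R(0)$ is large enough, then there are $\gamma\in(1.7,2)$, $\gamma'<\gamma$, an eigenvector $U_1\in\HH^\infty$ with $LU_1=\gamma U_1$, and a continuous linear functional $\ell$ on $\HH^3$ such that
\begin{equation}\label{linasym}
\|e^{tL}\Psi-\ell(\Psi)e^{\gamma t}U_1\|_s\leq C_se^{\gamma't}\|\Psi\|_s,\qquad t\geq0 .
\end{equation}
Moreover, \eqref{flow} has a solution $U^\infty(t)=U_*+\sum_{n\geq1}e^{n\gamma t}U_n$, with the series converging in each $\HH^s$ for sufficiently negative $t$, whose maximal future development contains a trapped sphere.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is contained in the proposition. For (iii) we use high order approximate solutions, as in \cite{Gr}. We may assume that $\ell(\Psi)=1$. Taylor expansion gives, formally,
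\[
\mathcal X\Big(U_*+\sum_n z^n\Psi_n\Big)=\sum_nz^n\big[L\Psi_n+B_n(\Psi_1,\dots,\Psi_{n-1})\big],
\]
where $B_n$ is a polynomial, continuous from $\HH^{s+1}$ to $\HH^s$, and homogeneous of degree $n$ when $\Psi_l$ has weight $l$. In particular $(n\gamma-L)U_n=B_n(U_1,\dots,U_{n-1})$. Define
\[
\Psi_1(t)=e^{tL}\Psi,\qquad \Psi_n(t)=\int_0^te^{t'L}B_n(\Psi_1,\dots,\Psi_{n-1})(t-t')\,dt'\quad(n\geq2).
\]
By \eqref{linasym}, induction, and dominated convergence, $e^{-n\gamma t}\Psi_n(t)$ is bounded and converges to $U_n$ in every $\HH^s$ as $t\to\infty$.

Fix $s$, and choose $M$ so that $(M+1)\gamma$ exceeds the constant $C_s$ in \eqref{stab}. The function $\widetilde U=U_*+\sum_{n\leq M}\eps^n\Psi_n$ has the same data as $U^\eps$, and solves \eqref{flow} up to an error $O((\eps e^{\gamma t})^{M+1})$ while $\eps e^{\gamma t}$ is small. By Lemma \ref{lwp} and a continuity argument there is $t_s$ such that $U^\eps$ exists, with $N>0$, on $[0,T_\eps+t_s]$, and $\|U^\eps-\widetilde U\|_s\leq C(\eps e^{\gamma t})^{M+1}$ there. Hence, for $t'\leq t_s$,
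\[
\limsup_{\eps\to0}\|U^\eps(T_\eps+t')-U^\infty(t')\|_s\leq Ce^{(M+1)\gamma t'} .
\]
By \eqref{stab} the same quantity at a time $t\in[t',t_s]$ is at most $Ce^{(M+1)\gamma t'+C_s(t-t')}$. Letting $t'\to-\infty$ proves (iii). Part (ii) follows from (i), (iii), and Cauchy stability, since constant phase rotations of $\phi$ do not change the metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The data have no anti-trapped spheres, by \eqref{metric}. For smooth, spherically symmetric, asymptotically flat data with one end and with this property, Kommemi \cite[Theorem 1.1, parts III, IV, VI]{Ko} proves the following. Trapped spheres lie in the black hole region. If this region is nonempty, then future null infinity is complete and $r\leq2M_f$ on the event horizon, where $M_f$ is the final Bondi mass.

Follow the ingoing null ray through the trapped sphere to the past and then, if necessary, the initial slice outward, until the horizon is reached. The function $r$ increases along this path, so $2M_f\geq r_0/2$. This proves (i).

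The set in (ii) is open by Cauchy stability and accumulates at the star by Theorem \ref{main}. It does not contain the star, by Penrose's theorem \cite{Pe}, since the star is null geodesically complete.
\end{proof}

\section{Some lemmas on the static solutions}\label{lemmas}

From now on the constants implicit in $\lesssim$ do not depend on the star. Let
\[
K=R'^2+a^2,\qquad \mathcal E=K+\Omega^2R^2,\qquad \mathcal P=K-\Omega^2R^2 .
\]
The quantities $\mathcal E/(2\Omega^2)$ and $\mathcal P/(2\Omega^2)$ are the energy density and the radial pressure. The static equations give
\begin{equation}\label{st1}
(r^2R')'=r^2(\Omega^2-\omega^2)R,\qquad (r^2\nu)'=r^2(2a^2-\Omega^2R^2),\qquad 2\nu c=kc^2+\mathcal P,
\end{equation}
\begin{equation}\label{st2}
(1/c)'=1-k+c^{-2}\Omega^2R^2,\qquad k'=(1+k)(\mathcal E/c-ck),\qquad S_*'=S_*K/c .
\end{equation}
The second identity in \eqref{st1} is the $tt$ component of \eqref{EKG}. We also have $dm/dr=r^2\mathcal E/(2\Omega^2)$ and $kc^2=2m\Omega^2/r^3\geq0$.

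\begin{lemma}\label{apriori}
For every boson star and any unit of time,
\begin{equation}\label{ap1}
R'\leq0\leq\mathcal P,\qquad \mathcal E\leq3kc^2,\qquad k\leq17,\qquad 0\leq\nu\leq9c,\qquad \Omega+|R'|\lesssim\omega,
\end{equation}
\begin{equation}\label{ap2}
c(x)\leq 19/(x-x_0)+8a(x_0)\qquad\text{for }x>x_0\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{st1} gives
\begin{equation}\label{tov}
(\mathcal P/\Omega^2)'=-(4cR'^2+2\nu K)/\Omega^2 .
\end{equation}
Since $2\nu\geq\mathcal P/c$, the function $S_*\mathcal P/\Omega^2$ is nonincreasing. It vanishes at infinity, so $\mathcal P\geq0$ and $\nu\geq0$. Thus $(r^2R')'$ changes sign at most once, from negative to positive. As $r^2R'$ vanishes at both ends, $R'\leq0$. By \eqref{tov} the function $\mathcal E/\Omega^2=\mathcal P/\Omega^2+2R^2$ is nonincreasing, so $2m\geq r^3\mathcal E/(3\Omega^2)$. This is the bound $\mathcal E\leq3kc^2$.

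We now argue as Buchdahl \cite{Bu}. We have $3\nu c\geq(\mathcal E+3\mathcal P)/2\geq2a^2-\Omega^2R^2$, so $\nu/r$ is nonincreasing by \eqref{st1}. Since $d\Omega/dr=\nu\sqrt{1+k}\geq\nu$, it follows that $\Omega\geq\nu r/2$, that is, $\nu\leq2c\sqrt{1+k}$. Then $k\leq2\nu/c\leq4\sqrt{1+k}$, which gives $k\leq17$ and $\nu\leq9c$.

The inequality $\mathcal P(0)\geq0$ says that $\Omega(0)\leq\omega$. If $\Omega=2\omega$ at some radius $r_1$, then $r^2\nu$ decreases beyond it, so $r^2\nu\leq4\omega r_1$ and $d\Omega/dr\leq20\omega r_1/r^2$ there. Hence $\Omega\leq22\omega$. Since $a\lesssim c$, we get $|(r^2R')'|\lesssim\omega ar^2\lesssim\omega(r^2)'$, and so $|R'|\lesssim\omega$.

Finally, $c'=2\nu c-c^2-K$. Therefore $y=c+2\nu\in[c,19c]$ satisfies $y'\leq3a^2-cy\leq3a(x_0)^2-y^2/19$ for $x>x_0$. The right side of \eqref{ap2} is a supersolution, and \eqref{ap2} follows.
\end{proof}

\begin{lemma}\label{exist}
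If $\omega/N_*(0)\to\infty$ along a sequence of boson stars, then $R(0)\to\infty$.
\end{lemma}

\begin{proof}
Normalize $\omega=1$, so that $\Omega(0)=N_*(0)\to0$, and suppose that $R(0)\leq b$. By \eqref{st1}, $\nu\leq2b^2x$. Thus, for any fixed $d\geq8$, eventually $\Omega^2\leq1/4$ and $R''+2cR'\leq-3R/4$ on $[0,d]$. Integration over $[1,d]$ gives $\int_1^dR\leq C_b$, so $R(d/4)\leq C_b/d$. By \eqref{ap2}, $c\leq C_b/d$ on $[d/2,d]$. If $d$ is large, then on this interval
\[
(rR)''=(kc^2-\Omega^2R^2+\Omega^2-1)\,rR\leq-rR/2 .
\]
This forces $R$ to vanish, a contradiction.
\end{proof}

We return to the normalization $\omega R(0)=1$ and assume that $R(0)\geq1$. Then $0<a\leq1$, $|a'|\lesssim\omega^2$, and $\mathcal E\lesssim1$. By \eqref{st2} and Lemma \ref{apriori} the function $1/c$ is uniformly Lipschitz, and it vanishes at $0$. Using \eqref{st2} again, we get $k\lesssim x^2$ and $1/c=x+O(x^3)$. With $h=\min(1,c)$, we conclude that
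\begin{equation}\label{unif}
|c-1/x|\lesssim1,\qquad a+\Omega R\lesssim c,\qquad h(y)\lesssim(1+|x-y|)\,h(x).
\end{equation}

A \emph{sequence of stars} will always mean one with $R(0)\to\infty$, so that $\omega\to0$. We index it by $j$, usually omit the index, and pass to subsequences freely.

\begin{lemma}\label{limits}
For a sequence of stars the following hold.

(i) $\sup_x\Omega R\to0$.

(ii) Along a subsequence $(a,c,k)$ converges, locally uniformly on $(0,\infty)$, to a limit $(1,c,k)$, which we call a \emph{core}. Every core satisfies
\begin{equation}\label{core}
(1/c)'=1-k,\qquad k+c^{-2}\leq 8/3,\qquad \lim_{x\to\infty}(c,k)=(1,1).
\end{equation}

(iii) If $x_j\to\infty$ and $a(x_j)\to a_0$, then $a(x_j+\cdot)$ and $c(x_j+\cdot)$ converge to $a_0$ locally uniformly. If $a_0>0$, then also $k(x_j+\cdot)\to1$.
\end{lemma}

\begin{proof}
(i) The function $y=\Omega R$ is uniformly bounded, and $y'=\nu y+O(\omega^2)$. Since $\mathcal P\geq0$, we also have $\nu'+2c\nu=2a^2-y^2\geq y^2-O(\omega^2)$. Suppose that $y(x_j)\geq\delta>0$. Translating by $x_j+1$ and passing to the limit, we obtain bounded functions on $[0,\infty)$ with $y'=\nu y$, $y\geq\delta$, $\nu\geq0$, and $\nu'+C\nu\geq\delta^2$. Then $\liminf_{x\to\infty}\nu>0$ and $y$ is unbounded, a contradiction.

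By (i), any limit of translates of $(c,k)$ with $c>0$ solves
\begin{equation}\label{model}
(1/c)'=1-k,\qquad k'=(1+k)(a_0^2/c-ck),
\end{equation}
where $a_0$ is the limit of $a$. If $a_0>0$, set $A=a_0^2/c^2$. Then
\[
A'=2cA(1-k),\qquad k'=c(1+k)(A-k),
\]
and the function $\mathcal L=A-\log A+2k-4\log(1+k)$ satisfies $\mathcal L'=-2c(1-k)^2$. The only invariant subset of $\{k=1\}$ is the point $(A,k)=(1,1)$. By LaSalle's principle, every forward or backward half-orbit that stays in a compact subset of $\{A>0,k\geq0\}$ converges to this point.

(iii) Since $1/c$ is uniformly Lipschitz, either $c(x_j+\cdot)\to0$, in which case $a_0=0$ by \eqref{unif}, or we obtain a bounded solution of \eqref{model} on $\R$ with $c>0$. In the latter case suppose that $a_0=0$. Then $k'=-(1+k)ck$ and $\int_{-\infty}^0c=\infty$, so the boundedness of $k$ forces $k\equiv0$. Thus $(1/c)'=1$ on $\R$, which is impossible. So $a_0>0$, and $A$ is bounded above and below. The orbit tends to $(1,1)$ in both directions. Hence $\mathcal L$ is constant and $(A,k)\equiv(1,1)$.

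(ii) Here $a_0=1$, and only the inequality in \eqref{core} remains to be proved. The function $G=3k-\frac32k^2-A$ satisfies
\[
G'+c(1-k)(1+3k)\,G=\tfrac92\,c\,k^2(1-k)^2\geq0 .
\]
It is bounded, and the integrating factor tends to $0$ as $x\to0$. Therefore $G\geq0$, and $A+k\leq4k-\frac32k^2\leq\frac83$.
\end{proof}

\section{Energy estimates}\label{energy}

\begin{proposition}\label{mode}
If $R(0)$ is large, then the spectrum of $L$ in $\{\Re\lambda>0\}$ is nonempty and consists of isolated, real, semisimple eigenvalues of finite multiplicity, with eigenvectors in $\HH^\infty$. Let $\gamma$ be the largest one and $\mathbf P$ its spectral projection. Then:

(i) $\|e^{tL}-e^{\gamma t}\mathbf P\|_{\HH^s\to\HH^s}\leq C_se^{\gamma't}$ for $t\geq0$, for some $\gamma'<\gamma$;

(ii) $\liminf\gamma^2\geq3$ along any sequence of stars;

(iii) the solution $e^{\gamma t}V_1$ of \eqref{lin} associated with an eigenvector satisfies $V_1=O(e^{-qx})$ for every $q<\gamma$.

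The constants in (i) and (iii) may depend on the star.
\end{proposition}

\begin{proof}
{\bf Step 1: compactness.} Write $L=L_0+\mathcal K$, where $L_0$ generates the Klein-Gordon flow on the fixed static metric, in the rotating frame. The group $e^{tL_0}$ conserves $\int N_*(|\Pi|^2+|\nabla\phi|^2)+S_*|\phi|^2$. By elliptic regularity it is bounded on each $\HH^s$. The remaining part is
\[
\mathcal K\Psi=\big(i\omega R\,\delta N/N_*,\ \operatorname{div}(\delta N\,\nabla R)-R\,\delta S\big),
\]
where $\delta N,\delta S$ are the variations of $N,S$ in the direction $\Psi$. By Lemma \ref{lwp} (i), $\mathcal K$ gains one derivative and exponential decay, so it is compact on $\HH^s$.

Thus the essential growth bound of $e^{tL}$ is at most $0$. For every $\delta>0$ the spectrum in $\{\Re\lambda\geq\delta\}$ consists of finitely many eigenvalues of finite multiplicity, and $e^{tL}=O(e^{\delta t})$ on the complementary spectral subspace \cite[Sections IV.2 and V.3]{EN}. Since $\mathcal K$ gains a derivative, the generalized eigenvectors belong to $\HH^\infty$.

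{\bf Step 2: a symmetric equation.} Consider a linearized solution in $\HH^\infty$ and write $\dot F=f_1+if_2$. Eliminating $\dot P$ from \eqref{lin}, we find
\begin{equation}\label{f12}
\begin{split}
\partial_t^2f_1&=r^{-2}(r^2f_1')'+(\omega^2-\Omega^2)f_1+2\omega(\partial_tf_2-a\dot\xi)+R'\dot\xi'-c^{-1}\Omega^2RZ,\\
\partial_t(\partial_tf_2-a\dot\xi)&=r^{-2}(r^2f_2')'+(\omega^2-\Omega^2)f_2-2\omega\partial_tf_1 .
\end{split}
\end{equation}
The function $R'/R$ is bounded, since it solves a Riccati equation with bounded coefficients on all of $[1,\infty)$. Let $D_1=\partial_x-c$, $D_2=\partial_x+c+R'/R$, and
\[
\Theta=(\Theta_1,\Theta_2)=\big(r\partial_tf_1,\ rR\,(f_2/R)'\big),\qquad Y=D_2\Theta_2-2\omega\Theta_1,\qquad B=R'\Theta_1+a\Theta_2 .
\]
Since $\partial_tf_1=\Re\dot P+\omega f_2$, this defines a bounded linear map $\Theta:\HH^s\to L^2(dx)$. From \eqref{lin} and \eqref{f12},
\begin{equation}\label{recover}
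\begin{gathered}
r\partial_t(\partial_tf_2-a\dot\xi)=Y,\qquad r\partial_tZ=2B,\\
r\partial_t\dot\xi'=\Gamma:=2(1+k-c^{-2}\Omega^2R^2)B-2c^{-1}\Omega^2R\,\Theta_1,
\end{gathered}
\end{equation}
and therefore
\[
\partial_t^2\Theta_1=-D_1^*D_1\Theta_1+(\omega^2-\Omega^2)\Theta_1+2\omega Y+R'\Gamma-2c^{-1}\Omega^2RB,\qquad \partial_t^2\Theta_2=-D_2^*Y+a\Gamma .
\]
This is $\partial_t^2\Theta+H\Theta=0$, where $H$ is the symmetric operator with quadratic form
\[
\mathcal Q(\Theta)=\int_0^\infty\Big\{(D_1\Theta_1)^2+Y^2+(\Omega^2-\omega^2)\Theta_1^2-2\Big(1+k-\frac{\Omega^2R^2}{c^2}\Big)B^2+\frac{4\Omega^2R}{c}B\Theta_1\Big\}dx .
\]
There are no boundary terms at $x=0$, because $\Theta$, $D_1\Theta_1$, and $Y$ vanish there.

If $L\Psi=\lambda\Psi$ with $\Re\lambda>0$, then $H\Theta(\Psi)=-\lambda^2\Theta(\Psi)$. The definition of $\Theta_1$ and \eqref{recover} recover $f_1,Z,\dot\xi,f_2$, and hence $\Psi$, from $\Theta(\Psi)$. So $\Theta(\Psi)\neq0$ when $\Psi\neq0$, and $\lambda$ is real. If in addition $(L-\lambda)\widetilde\Psi=\Psi\neq0$, then $(H+\lambda^2)\Theta(\widetilde\Psi)=-2\lambda\Theta(\Psi)$, which contradicts the symmetry of $H$. Thus $\lambda$ is semisimple.

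{\bf Step 3: growth.} Fix $\psi_0\in C_c^\infty(\R)$ with $\|\psi_0\|_{L^2}=1$, and let $\psi(x)=\psi_0(x-1/\omega)$. Since $a(1/\omega)\to1$, Lemma \ref{limits} gives
\[
-\mu^2:=\mathcal Q(0,\psi)\longrightarrow\int(\psi_0'+\psi_0)^2-4\psi_0^2=\int\psi_0'^2-3 .
\]
This limit can be made arbitrarily close to $-3$. Take the data
\[
f_1=0,\qquad f_2=-R\int_x^\infty\frac{\psi}{rR},\qquad \dot P=-\omega f_2 .
\]
The first variations of $|\phi|^2$, $|\nabla\phi|^2$, and $|\Pi|^2$ vanish, so $\dot\xi=Z=0$ and $\partial_t\dot F=0$ at $t=0$. By \eqref{f12}, $\Theta(0)=(0,\psi)$ and $\partial_t\Theta(0)=0$.

The energy $\|\partial_t\Theta\|^2+\mathcal Q(\Theta)=-\mu^2$ is conserved. So $I=\|\Theta\|_{L^2}$ satisfies $(I^2)_{tt}=4\|\partial_t\Theta\|^2+2\mu^2$, and the Cauchy-Schwarz inequality gives $(\log I)_{tt}\geq\mu^2/I^2$. Hence $I\to\infty$ and $(\log I)_t^2\geq\mu^2(1-I^{-2})$. The growth bound of $e^{tL}$ is therefore at least $\mu$. With Steps 1 and 2, this proves the existence of $\gamma$, as well as (i) and (ii).

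{\bf Step 4: decay.} For an eigenvector and $\varphi=e^{q\min(x,d)}$, $0<q<\gamma$, we have
\[
\mathcal Q(\varphi\Theta)+\gamma^2\|\varphi\Theta\|^2=\|\varphi'\Theta\|^2\leq q^2\|\varphi\Theta\|^2 .
\]
As $x\to\infty$, the last three terms in the integrand of $\mathcal Q$ are bounded below by $-o(1)|\Theta|^2$. Letting $d\to\infty$, we get $e^{qx}\Theta\in H^1(1,\infty)$. The equation $H\Theta=-\gamma^2\Theta$ gives the same decay for higher derivatives, and (iii) follows from \eqref{recover}.
\end{proof}

\section{Elliptic estimates}\label{elliptic}

We now estimate $\lambda-\mathcal A-\mathcal B$, for real $\lambda$, uniformly in the star. For a Lipschitz function $\vartheta$ with $\vartheta'\geq3/2$, let $X_\vartheta$ be the space of continuous functions on $[0,\infty)$ with
\[
\|V\|_{X_\vartheta}=\sup_{x\geq0}\,e^{\vartheta(x)}|V(x)|/h(x)<\infty .
\]
We write $X_q$ when $\vartheta=qx$. The domain of $\mathcal A$ is $\{V\in X_\vartheta:\mathcal AV\in X_\vartheta\}$. By \eqref{unif} the map $f\mapsto\int_x^\infty f$ is uniformly bounded on these spaces. By \eqref{ap1} and \eqref{unif}, so is $\mathcal B$.

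\subsection{The limit problems}
Along a sequence of stars, the coefficients $\omega$, $R'$, $\Omega^2$, $c^{-1}\Omega^2R$, and $ac^{-2}\Omega^2R^2$ tend to zero uniformly. Up to terms that tend to zero in operator norm, the equation $(\lambda-\mathcal A-\mathcal B)V=0$ therefore consists of the closed system
\begin{equation}\label{lim}
\lambda\dot\Phi=\dot P'+ia(1+k)Z,\qquad \lambda\dot P=\dot\Phi'+2c\dot\Phi,\qquad \lambda Z=2a\Im\dot\Phi
\end{equation}
and the equation
\begin{equation}\label{limF}
\lambda\dot F=\dot P-ia\int_x^\infty(1+k)Z .
\end{equation}
The \emph{core problem} is \eqref{lim} on $(0,\infty)$, with the coefficients of a core. The \emph{plateau problem} is \eqref{lim} on $\R$, with $a=c=a_0\in[0,1]$ and $k=1$. For $\lambda\geq\sqrt3$ let
\[
\kappa_\lambda(a_0)=a_0+\sqrt{\lambda^2-3a_0^2}\,.
\]
This function is concave in $a_0$, and $\kappa_\lambda(0)=\lambda$. If $\lambda\geq2$, then $\kappa_\lambda(1)\geq\lambda$, so $\kappa_\lambda\geq\lambda$ on $[0,1]$.

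\begin{lemma}\label{liouville}
Assume that $\lambda\geq\sqrt3$ and $3/2\leq q_1\leq\vartheta'\leq q_2<\lambda$. Let $(\dot\Phi,\dot P,Z)$ be a nonzero solution of one of the limit problems, bounded by $C(1+|x|)e^{-\vartheta(x)}$.

(i) For the core problem, $\lambda^2\leq11/3$ and $\kappa_\lambda(1)\geq q_1$.

(ii) For the plateau problem, $\kappa:=\kappa_\lambda(a_0)\in[q_1,q_2]$. In particular $a_0>0$ and $\lambda<2$. The solution is a real multiple of $\big(i\lambda,\ i(2a_0-\kappa),\ 2a_0\big)e^{-\kappa x}$.
\end{lemma}

\begin{proof}
Eliminating $\dot P$ and $Z$ gives
\begin{equation}\label{scalar}
\lambda^2\dot\Phi=(\dot\Phi'+2c\dot\Phi)'+2ia^2(1+k)\Im\dot\Phi .
\end{equation}
For the plateau problem, the solutions $e^{-\kappa x}$ have $\kappa=a_0\pm\sqrt{\lambda^2+a_0^2}$ for the real part and $\kappa=a_0\pm\sqrt{\lambda^2-3a_0^2}$ for the imaginary part. The bounds at $\pm\infty$ allow only exponents in $[q_1,q_2]\subset(1,\lambda)$. Only $\kappa_\lambda(a_0)$ can lie there, and it is then a simple root. This proves (ii).

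For the core problem, define $r$ by $r'/r=c$, so that $r\sim Cx$ near $0$ and $r=e^{x+o(x)}$ at infinity. Let $D=\partial_x+c$, and let $\psi$ be $r\Re\dot\Phi$ or $r\Im\dot\Phi$. Both $\psi$ and $D\psi$ vanish at $0$ and decay exponentially. For the real part, \eqref{scalar} gives $\int\lambda^2\psi^2+(D\psi)^2=0$, so $\Re\dot\Phi=0$. For the imaginary part it gives
\[
\int\lambda^2\psi^2+(D\psi)^2=\int2(1+k)\psi^2 .
\]
On the other hand, since $(1/c)'=1-k$,
\[
0\leq\int(D\psi-\psi/c)^2=\int(D\psi)^2-(1+k-c^{-2})\psi^2 .
\]
Hence $\lambda^2\int\psi^2\leq\int(1+k+c^{-2})\psi^2\leq\frac{11}3\int\psi^2$, by \eqref{core}.

Finally, the coefficient matrix of the system for $(\Im\dot\Phi,\Im\dot P)$ converges as $x\to\infty$ to a matrix with eigenvalues $-1\pm\sqrt{\lambda^2-3}$. By Gronwall's inequality in an adapted norm, a nonzero solution is bounded below by a multiple of $e^{-(\kappa_\lambda(1)+\delta)x}$ for $x\geq1$, for any $\delta>0$. Thus $q_1\leq\kappa_\lambda(1)$.
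\end{proof}

\begin{lemma}\label{compact}
For a sequence of stars, assume that $\lambda_j\to\lambda\geq\sqrt3$, that $3/2\leq\vartheta_j'\leq C$, and that
\[
\|V_j\|_{X_{\vartheta_j}}=1,\qquad \|(\lambda_j-\mathcal A-\mathcal B)V_j\|_{X_{\vartheta_j}}\to0 .
\]
Choose $x_j$ so that $\widetilde V_j=e^{\vartheta_j(x_j)}V_j/h(x_j)$ satisfies $|\widetilde V_j(x_j)|\geq1/2$. Along a subsequence one of the following holds.

(i) The sequence $x_j$ is bounded, and the first three components of $\widetilde V_j$ converge to a nonzero solution of a core problem.

(ii) We have $x_j\to\infty$ and $a(x_j)\to a_0$, and the first three components of $\widetilde V_j(x_j+\cdot)$ converge to a nonzero solution of the plateau problem.

The convergence is locally uniform. The limit is bounded by $C(1+|x|)e^{-\vartheta}$, where $\vartheta$ is the limit of $\vartheta_j-\vartheta_j(x_j)$, translated in the same way.
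\end{lemma}

\begin{proof}
The bound follows from \eqref{unif}. The equation shows that the normalized functions $\dot P_j'$ and $x^{-2}(x^2\dot\Phi_j)'$ are locally bounded. Since $\dot\Phi_j$ is bounded near $0$, both $\dot P_j$ and $\dot\Phi_j$ are locally uniformly Lipschitz, up to $x=0$. So a subsequence converges. The third equation in \eqref{lim} gives the convergence of $Z_j$, and Lemma \ref{limits} identifies the limit problem. If the limit were zero, then \eqref{limF} and dominated convergence would give $\dot F_j\to0$ locally uniformly as well. This contradicts $|\widetilde V_j(x_j)|\geq1/2$.
\end{proof}

\subsection{The resolvent and the leading eigenvalue}
For the rest of the paper $p=99/100$.

\begin{proposition}\label{resolvent}
If $R(0)$ is large, $\lambda\geq2$, and $3/2\leq q\leq p\lambda$, then $\lambda-\mathcal A-\mathcal B$ is invertible on $X_q$, and its inverse has norm $\lesssim1/\lambda$.
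\end{proposition}

\begin{proof}
Consider first the equation $(\lambda-\mathcal A)V=(G_1,G_2,G_3,G_4)$. Regard $\dot P,G_2$ as radial functions and $\dot\Phi,G_1$ as radial, hence curl-free, vector fields on $\R^3$. With $E(y)=e^{-\lambda|y|}/(4\pi|y|)$, the unique bounded solution is
\[
\dot\Phi=E*(\lambda G_1+\nabla G_2),\qquad \dot P=E*(\lambda G_2+\operatorname{div}G_1),\qquad (Z,\dot F)=(G_3,G_4)/\lambda .
\]
Since $\int(\lambda E+|\nabla E|)(1+|y|)e^{p\lambda|y|}\,dy\lesssim1/\lambda$, it follows from \eqref{unif} that $\|(\lambda-\mathcal A)^{-1}\|\lesssim1/\lambda$ on $X_q$. A Neumann series proves the proposition for $\lambda\geq\lambda_0$, where $\lambda_0$ is an absolute constant.

For $\lambda\in[2,\lambda_0]$ and large $R(0)$ we have the a priori bound $\|V\|_{X_q}\lesssim\|(\lambda-\mathcal A-\mathcal B)V\|_{X_q}$. Otherwise Lemma \ref{compact} would give a nonzero solution of a limit problem with $\lambda\geq2$, contrary to Lemma \ref{liouville}. Invertibility follows by decreasing $\lambda$ continuously from $\lambda_0$, with $q$ fixed.
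\end{proof}

\begin{proposition}\label{simple}
If $R(0)$ is large, then $\gamma\in(1.7,2)$ and $\gamma$ is a simple eigenvalue. Any limit $\gamma_*$ of $\gamma$ along a sequence of stars satisfies
\begin{equation}\label{gap}
3\leq\gamma_*^2\leq11/3,\qquad \kappa_{\gamma_*}(1)<p\gamma_* .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{mode}, $\gamma>1.7$ and the eigenfunctions $V_1$ belong to $X_q$ for all $q\in[3/2,\gamma)$. So $\gamma<2$ by Proposition \ref{resolvent}. Write $\kappa=\kappa_{\gamma_*}$, and apply Lemmas \ref{compact} and \ref{liouville} to $V_1$ with the weight $3x/2$. In the core case $\gamma_*^2\leq11/3$. In the plateau case $\kappa(a_0)=3/2$, so $\kappa(1)\leq3/2$ by concavity, and $\gamma_*^2\leq13/4$. The last inequality in \eqref{gap} is equivalent to $4-2p\gamma_*>(1-p^2)\gamma_*^2$, which holds because $\gamma_*<1.92$.

Suppose that the eigenspace has dimension at least two along a sequence of stars. Let $q_*=p\gamma_*$. Since $\kappa$ is concave and $\kappa(1)<q_*<\kappa(0)$, there is $a_*\in(0,1)$ such that $\kappa\geq q_*$ on $[0,a_*]$ and $\kappa\leq q_*$ on $[a_*,1]$. Choose $y_j$ with $a(y_j)=a_*$, so that $y_j\to\infty$. Choose also nonzero eigenfunctions with $Z(y_j)=0$. Apply Lemmas \ref{compact} and \ref{liouville} with
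\[
\vartheta_j(x)=q_*x-\delta|x-y_j|,\qquad \delta=1/100 .
\]
There are four cases.
\begin{itemize}
\item If $x_j$ is bounded, then $\kappa(1)\geq q_*+\delta$.
\item If $x_j\to\infty$ and $x_j-y_j\to-\infty$, then $a_0\geq a_*$ and $\kappa(a_0)=q_*+\delta$.
\item If $x_j-y_j\to+\infty$, then $a_0\leq a_*$ and $\kappa(a_0)=q_*-\delta$.
\item If $x_j-y_j$ is bounded, then the $Z$ component of the limit has a zero.
\end{itemize}
The first three contradict the choice of $a_*$, and the last contradicts Lemma \ref{liouville} (ii).
\end{proof}

Thus $\mathbf P\Psi=\ell(\Psi)U_1$, and \eqref{linasym} holds for any choice of the eigenvector $U_1$. It remains to construct $U^\infty$ and to choose the sign of $U_1$.

\section{The unstable manifold, I: uniform construction}\label{ancient}

Let $q=p\gamma$ and $z=e^{\gamma t}$. Let $V_1$ be an eigenfunction, of either sign, with $\|V_1\|_{X_q}=\eta$.

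\begin{proposition}\label{series}
There is an absolute constant $\eta>0$ such that, for large $R(0)$, the system \eqref{sys}--\eqref{xi} has a smooth solution on $\{t<px\}$ whose deviation from the star is
\begin{equation}\label{ser}
V=\sum_{n\geq1}z^nV_n(x),\qquad \sum_{n\geq1}n\|V_n\|_{X_{nq}}\leq2\eta .
\end{equation}
It satisfies $|\xi|\leq1/200$ and defines a smooth solution of \eqref{EKG}. The corresponding solution of \eqref{flow} is a power series in $z$ that converges in every $\HH^s$ for small $z$.
\end{proposition}

\begin{proof}
{\bf Step 1: the fixed point.} For $l\in\{0,1\}$ let $\mathbb X^l$ be the space of series $\sum_{n\geq1}z^nV_n$ with norm $\sum n^l\|V_n\|_{X_{nq}}$. Let $\mathbb A$ be the Banach algebra of series $\sum_{n\geq0}z^nA_n(x)$ with norm $\sum\sup_xe^{nqx}|A_n|$. Complex conjugation acts on the coefficients. Then $\mathbb X^0\subset\mathbb A$ and $\mathbb A\cdot\mathbb X^0\subset\mathbb X^0$. Since $h\leq c$, division by $c$ maps $\mathbb X^0$ to $\mathbb A$. Moreover $\partial_t=\gamma z\partial_z$ maps $\mathbb X^1$ to $\mathbb X^0$, and $\int_x^\infty$ maps $\mathbb X^0$ to itself. All these maps are uniformly bounded.

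In particular $\zeta=Z/c\in\mathbb A$. The equation \eqref{xi} and the mass term in \eqref{sys} can be written as
\[
\begin{split}
\xi'&=\Big(1+k-\frac{\Omega^2R^2}{c^2}\Big)\frac{e^\zeta-1}{\zeta}Z-e^\zeta\Big(\frac{2\Omega^2R}{c}\Re\dot F+\Omega^2\frac{|\dot F|^2}{c}\Big),\\
\Omega^2(e^\zeta F-R)&=\frac{\Omega^2R}{c}\,\frac{e^\zeta-1}{\zeta}Z+\Omega^2e^\zeta\dot F .
\end{split}
\]
By \eqref{ap1} and \eqref{unif}, these expressions and $\xi$ are analytic functions of $V\in\mathbb X^0$ with values in $\mathbb X^0$, with uniform bounds. In the other terms of \eqref{sys} the large function $R$ occurs only through $R'$ and $\omega R\leq1$. The only derivatives of $V$ in nonlinear terms occur in $(e^{-\xi}-1)\partial_tV$. Hence \eqref{sys} reads
\[
(\partial_t-\mathcal A-\mathcal B)V=\mathcal N(V),
\]
where $\mathcal N(V)$ contains only powers $z^n$ with $n\geq2$, $\mathcal N(0)=0$, and, on the unit ball of $\mathbb X^1$,
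\[
\|\mathcal N(V)-\mathcal N(\widetilde V)\|_{\mathbb X^0}\lesssim(\|V\|_{\mathbb X^1}+\|\widetilde V\|_{\mathbb X^1})\|V-\widetilde V\|_{\mathbb X^1}.
\]
By Proposition \ref{resolvent}, the operator $\mathcal R$ that applies $(n\gamma-\mathcal A-\mathcal B)^{-1}$ to the $n$th coefficient, $n\geq2$, is uniformly bounded from $\mathbb X^0$ to $\mathbb X^1$. For small $\eta$, the contraction principle solves $V=zV_1+\mathcal R\mathcal N(V)$. This gives \eqref{ser} and the bound on $\xi$.

{\bf Step 2: regularity.} Treat real and imaginary parts as separate unknowns, so that $z$ may be complex. Then $V$ is holomorphic for $|z|<e^{qx}$ and $|V|\leq2\eta|z|e^{-qx}$. Cauchy's estimates control its $t$ derivatives on smaller discs.

Extend $P,F,\xi$ evenly and $\Phi,Z$ oddly to $x<0$. The functions $1/c$ and $c-1/x$ are smooth and odd. Suppose that $V$ is $C^l$ in $x$. Then $\xi\in C^{l+1}$ by \eqref{xi}. By \eqref{sys}, the functions $P'$ and $G=\Phi'+2\Phi/x$ are $C^l$. Since
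\[
\Phi'(x)=G(x)-2\int_0^1\rho^2G(\rho x)\,d\rho,
\]
we get $P,\Phi\in C^{l+1}$. The equations for $Z$ and $F$, solved coefficientwise, give $Z,F\in C^{l+1}$.

Thus the solution is smooth, including at the center. For a fixed star, each derivative of $V$ is $O((1+x)^C|z|e^{-qx})$ for $|z|\leq e^{qx}/2$, which gives the convergence in $\HH^s$. The same argument gives derivative bounds independent of the star on any interval where $c$ is bounded above and below, when $|z|e^{-qx}$ stays below a constant less than $1$.

{\bf Step 3: the constraints.} The equations for $\Phi$ and $F$ imply $(\partial_t+i\omega)(\Phi-F')=0$. Letting $t\to-\infty$, we get $\Phi=F'$. Hence \eqref{red1}, \eqref{mom}, and the formula for $N$ in \eqref{red2} hold. Using these equations one computes
\[
\partial_t\partial_r\log S=2rN\partial_rJ+4J\partial_r(rN)-2rS\Re(\overline\phi\,\Pi)=r\,\partial_t(|\Pi|^2+|\partial_r\phi|^2).
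\]
So $\partial_r\log S-r(|\Pi|^2+|\partial_r\phi|^2)$ is independent of $t$, and it vanishes as $t\to-\infty$. Thus the formula for $S$ in \eqref{red2} holds as well.
\end{proof}

\section{The unstable manifold, II: the trapped sphere}\label{trap}

To finish the proof of Proposition \ref{mainprop}, it suffices to show that every sequence of stars has a subsequence along which, for one sign of $V_1$, the solution of Proposition \ref{series} develops a trapped sphere.

We may assume that $\gamma\to\gamma_*$, and we set $q_*=p\gamma_*$. Apply Lemma \ref{compact} to $V_1/\eta$ with the weight $qx$. The core case is excluded by Lemma \ref{liouville} (i) and \eqref{gap}. So $x_j\to\infty$, $a(x_j)\to a_0>0$, and $\kappa_{\gamma_*}(a_0)=q_*$. We choose the sign of $V_1$ so that the $Z$ component of the limit is positive.

\medskip
{\bf Step 1: the limit is self-similar.} Translate the origin of the $(t,x)$ plane to $(px_j,x_j)$. This preserves $\tau=t-px$. By Proposition \ref{series} and its proof, a subsequence of $(\Phi,P,Z,\xi)$ converges in $C^\infty_{loc}(\{\tau<0\})$, and also coefficientwise. The limit is a power series in $e^{\gamma_*t}$ whose $n$th coefficient is $O(e^{-nq_*x})$ on $\R$. By Lemma \ref{limits} it solves
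\begin{equation}\label{limsys}
\begin{aligned}
e^{-\xi}\partial_t\Phi&=P'+\xi'P,& e^{-\xi}\partial_tZ&=2\Re(\overline P\Phi),\\
e^{-\xi}\partial_tP&=\Phi'+2a_0\Phi+\xi'\Phi,\qquad& \xi'&=2a_0(e^\zeta-1),\quad Z=a_0\zeta .
\end{aligned}
\end{equation}
The coefficient of order $n\geq2$ solves an inhomogeneous plateau problem with $\lambda=n\gamma_*\geq2$, whose source depends only on lower coefficients. By Lemma \ref{liouville} (ii), it is determined by them.

The system \eqref{limsys} is invariant under the flow of $\mathbf K=\partial_x+p\partial_t$ and under the map $(\Phi,P)\mapsto(-\overline\Phi,-\overline P)$. The terms of order $0$ and $1$ are also invariant, by Lemma \ref{liouville} (ii). Therefore the whole limit is invariant: it depends only on $\tau$, and $\Phi,P$ are purely imaginary. By our choice of sign,
\begin{equation}\label{sign}
\zeta>0\qquad\text{for all sufficiently negative }\tau .
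\end{equation}

The first equation in \eqref{limsys} shows that $i\,d\chi=e^\xi P\,dt+\Phi\,dx$ defines a real function $\chi$. Let $\epsilon_1=r(x_j)$ and $\epsilon_2=r(x_j)R(x_j)$. At $x_j$ we have $\Omega^2/r^2=(1+k)c^2\to2a_0^2$, while $\Omega\to0$ and $\Omega R\to0$. Hence $\epsilon_1,\epsilon_2\to0$. The rescaled fields
\[
g_j=\epsilon_1^{-2}g,\qquad \phi_j=e^{-i\omega px_j}\phi-R(x_j)
\]
solve
\begin{equation}\label{scaled}
\mathrm{Ric}(g_j)=2\Re(d\phi_j\otimes d\overline{\phi_j})+|\epsilon_1\phi_j+\epsilon_2|^2g_j,\qquad \square_{g_j}\phi_j=\epsilon_1(\epsilon_1\phi_j+\epsilon_2).
\end{equation}
The functions $\phi_j$ are locally bounded, since $\omega R\leq1$ and $R',\dot F$ are bounded. By \eqref{metric2}, along a subsequence $\phi_j\to i\chi+\mathrm{const}$ and
\[
g_j\to g_\infty=r^2\big[2a_0^2e^\zeta(-e^{2\xi}dt^2+dx^2)+\gS\big],\qquad r=e^{a_0x},
\]
in $C^\infty_{loc}(\{\tau<0\})$. From here on $r$ denotes the rescaled area radius. The limit satisfies $\mathrm{Ric}(g_\infty)=2\,d\chi\otimes d\chi$ and $\square_{g_\infty}\chi=0$.

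\medskip
{\bf Step 2: reduction to a planar system.} Since $pe^\xi<1$, we can define null coordinates, increasing to the future, by
\[
du=a_0\,\frac{e^\xi dt-dx}{1-pe^\xi},\qquad dv=a_0\,\frac{e^\xi dt+dx}{1+pe^\xi}.
\]
These forms are closed, because they are invariant under $\mathbf K$ and have constant contraction with it. We have $\mathbf K=a_0(\partial_v-\partial_u)$, and $\sigma=u+v$ is an increasing function of $\tau$. Thus
\[
g_\infty=r^2\big[-4w(\sigma)\,du\,dv+\gS\big],\qquad w>0 .
\]
Clearly $\mathbf K\log r=a_0$. The function $\mathbf K\chi$ is constant, since $d\chi$ is invariant, and letting $\tau\to-\infty$ shows that it equals $pa_0$. Hence there are functions $\alpha(\sigma)$, $\beta=1-\alpha$, and $\theta(\sigma)$ such that
\begin{equation}\label{forms}
d\log r=\alpha\,dv-\beta\,du,\qquad d\chi=\theta\,dv+(\theta-p)\,du .
\end{equation}
As $\sigma\to-\infty$, both $\alpha$ and $\theta$ tend to $\alpha_0=(1+p)/2$.

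The equations $\partial_u(r\partial_vr)=-wr^2$ and $\square_{g_\infty}\chi=0$ become
\begin{equation}\label{ode1}
\alpha_\sigma=2\alpha\beta-w,\qquad \theta_\sigma=\beta\theta-\alpha(\theta-p).
\end{equation}
The two Raychaudhuri equations become
\[
\alpha_\sigma-\alpha w_\sigma/w-\alpha^2=-\theta^2,\qquad \alpha_\sigma+\beta w_\sigma/w-\beta^2=-(\theta-p)^2 .
\]
Eliminating $w_\sigma$ gives $\alpha_\sigma=\alpha\beta-\beta\theta^2-\alpha(\theta-p)^2$. After rearranging, we arrive at
\begin{equation}\label{ode2}
\begin{split}
\alpha_\sigma&=-(\alpha_0-\alpha)^2-(\theta-\alpha_0)(\theta+\alpha_0-2p\alpha),\\
\theta_\sigma&=(1-2\alpha)(\theta-\alpha_0)+(\alpha_0-\alpha).
\end{split}
\end{equation}

\medskip
{\bf Step 3: the orbit becomes trapped.} Computing $g_\infty(\nabla r,\nabla r)$ in both coordinate systems gives $\alpha\beta/w=e^{-\zeta}/2$. So $\alpha_\sigma=w(e^{-\zeta}-1)$ by \eqref{ode1}. By \eqref{sign}, $\alpha<\alpha_0$ for very negative $\sigma$. Since $1-2\alpha\to-p$ and $\theta$ is bounded as $\sigma\to-\infty$, integrating the second equation in \eqref{ode2} from $-\infty$ gives $\theta>\alpha_0$ there.

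Now continue the solution of \eqref{ode2} forward in $\sigma$. As long as $0\leq\alpha<\alpha_0$, the second equation keeps $\theta$ finite and larger than $\alpha_0$. The first equation then gives $\alpha_\sigma\leq-(\alpha_0-\alpha)^2$. Therefore $\alpha$ reaches $0$ at a finite value of $\sigma$, with $\alpha_\sigma<0$. The function $w=2\alpha\beta-\alpha_\sigma$ is positive up to and including that value. Choose $\sigma_1$ slightly larger, so that $\alpha(\sigma_1)<0$ and $w>0$ on $(-\infty,\sigma_1]$.

The formulas \eqref{forms} extend $(g_\infty,\chi)$ analytically to a neighborhood of $\{\sigma\leq\sigma_1\}$, and the field equations persist by analyticity. On $\{\sigma=\sigma_1\}$ we have
\begin{equation}\label{trapped}
\partial_vr=\alpha r<0,\qquad \partial_ur=-\beta r<0 .
\end{equation}

\medskip
{\bf Step 4: return to the stars.} Let $\Delta$ be a compact characteristic triangle with vertex on $\{\sigma=\sigma_1\}$ and base on the spacelike line $\{\tau=-2\}$. Near the base, choose null coordinates for $g_j$ that agree with $(u,v)$ on this line, and write $g_j=-\Lambda^2du\,dv+r^2\gS$. The system \eqref{scaled} consists of the wave equations
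\[
\begin{split}
\partial_u(r\partial_vr)&=-\tfrac14\Lambda^2\big(1-r^2|\epsilon_1\phi_j+\epsilon_2|^2\big),\\
\partial_u\partial_v\log\Lambda&=r^{-2}\big(\tfrac14\Lambda^2+\partial_ur\,\partial_vr\big)-\Re(\partial_u\phi_j\,\overline{\partial_v\phi_j}),\\
r\partial_u\partial_v\phi_j&=-\partial_ur\,\partial_v\phi_j-\partial_vr\,\partial_u\phi_j-\tfrac14\Lambda^2r\,\epsilon_1(\epsilon_1\phi_j+\epsilon_2)
\end{split}
\]
and the two Raychaudhuri equations, which are propagated by them. This is a semilinear system in $1+1$ dimensions that depends smoothly on $(\epsilon_1,\epsilon_2)$. Its data on a slightly enlarged base converge smoothly to those of the limit, which is regular near $\Delta$ with $r,\Lambda>0$. By continuous dependence, for large $j$ the solution exists near $\Delta$ and converges in $C^1(\Delta)$. By \eqref{trapped}, the vertex is a trapped sphere of $g_j$.

It remains to place this sphere in the development of $U^\infty$. We go back to the original coordinates. Choose a smooth function $T(x)$, constant near $0$ and near infinity, with $0\leq T'\leq p$, such that $T=px-2$ on an interval $[1,d]$ that contains the enlarged base of $\Delta$. Then $T\leq px-1$, so the region $\{t<T(x)+1/2\}$ lies in the domain of Proposition \ref{series}. Causal curves there satisfy $|dx/dt|\leq e^{1/200}<1/p$. Hence the graph $\{t=T(x)\}$ and the slices $\{t=t_0\}$, $t_0<\min T$, are spacelike Cauchy hypersurfaces of this region, and they have the same maximal development. That development contains the development of the enlarged base of $\Delta$, and with it the trapped sphere. This proves Proposition \ref{mainprop}. \qed

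\begin{thebibliography}{99}

\bibitem{BW} P. Bizo\'n and A. Wasserman, On existence of mini-boson stars, Comm. Math. Phys. 215 (2000), 357--373.

\bibitem{Br} P. R. Brady, Self-similar scalar field collapse: naked singularities and critical behavior, Phys. Rev. D 51 (1995), 4168--4176.

\bibitem{Bu} H. A. Buchdahl, General relativistic fluid spheres, Phys. Rev. 116 (1959), 1027--1034.

\bibitem{CFL} X. Cabr\'e, E. Fontich, and R. de la Llave, The parameterization method for invariant manifolds I, Indiana Univ. Math. J. 52 (2003), 283--328.

\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. 14 (1969), 329--335.

\bibitem{Ch91} D. Christodoulou, The formation of black holes and singularities in spherically symmetric gravitational collapse, Comm. Pure Appl. Math. 44 (1991), 339--373.

\bibitem{Ch94} D. Christodoulou, Examples of naked singularity formation in the gravitational collapse of a scalar field, Ann. of Math. 140 (1994), 607--653.

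\bibitem{Ch09} D. Christodoulou, The Formation of Black Holes in General Relativity, EMS, Z\"urich, 2009.

\bibitem{DM} T. Duyckaerts and F. Merle, Dynamics of threshold solutions for energy-critical wave equation, Int. Math. Res. Pap. (2008), rpn002.

\bibitem{EN} K.-J. Engel and R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Grad. Texts in Math. 194, Springer, 2000.

\bibitem{GW} M. Gleiser and R. Watkins, Gravitational stability of scalar matter, Nucl. Phys. B 319 (1989), 733--746.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{HLR} M. Had\v zi\'c, Z. Lin, and G. Rein, Stability and instability of self-gravitating relativistic matter distributions, Arch. Ration. Mech. Anal. 241 (2021), 1--89.

\bibitem{HM} Z. Hao and S. Miao, On stability analysis for steady states of the free boundary hard phase model in general relativity, arXiv:2311.00955.

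\bibitem{HC} S. H. Hawley and M. W. Choptuik, Boson stars driven to the brink of black hole formation, Phys. Rev. D 62 (2000), 104024.

\bibitem{IP1} A. D. Ionescu and B. Pausader, On the global regularity for a wave-Klein-Gordon coupled system, Acta Math. Sin. (Engl. Ser.) 35 (2019), 933--986.

\bibitem{IP2} A. D. Ionescu and B. Pausader, The Einstein-Klein-Gordon Coupled System: Global Stability of the Minkowski Solution, Ann. of Math. Stud. 213, Princeton University Press, 2022.

\bibitem{Ka} D. J. Kaup, Klein-Gordon geon, Phys. Rev. 172 (1968), 1331--1342.

\bibitem{Ko} J. Kommemi, The global structure of spherically symmetric charged scalar field spacetimes, Comm. Math. Phys. 323 (2013), 35--106.

\bibitem{LMP} G. Laval, C. Mercier, and R. Pellat, Necessity of the energy principles for magnetostatic stability, Nuclear Fusion 5 (1965), 156--158.

\bibitem{LP} T. D. Lee and Y. Pang, Stability of mini-boson stars, Nucl. Phys. B 315 (1989), 477--516.

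\bibitem{LM1} P. G. LeFloch and Y. Ma, The global nonlinear stability of Minkowski space for self-gravitating massive fields. The wave-Klein-Gordon model, Comm. Math. Phys. 346 (2016), 603--665.

\bibitem{LM2} P. G. LeFloch and Y. Ma, The Global Nonlinear Stability of Minkowski Space for Self-Gravitating Massive Fields, World Scientific, 2018.

\bibitem{MZ} C. W. Misner and H. S. Zapolsky, High-density behavior and dynamical stability of neutron star models, Phys. Rev. Lett. 12 (1964), 635--637.

\bibitem{Pe} R. Penrose, Gravitational collapse and space-time singularities, Phys. Rev. Lett. 14 (1965), 57--59.

\bibitem{Ri} H. Ringstr\"om, The Cauchy Problem in General Relativity, EMS, Z\"urich, 2009.

\bibitem{RB} R. Ruffini and S. Bonazzola, Systems of self-gravitating particles in general relativity and the concept of an equation of state, Phys. Rev. 187 (1969), 1767--1783.

\bibitem{SS} E. Seidel and W.-M. Suen, Dynamical evolution of boson stars: perturbing the ground state, Phys. Rev. D 42 (1990), 384--403.

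\bibitem{Wa} Q. Wang, An intrinsic hyperboloid approach for Einstein Klein-Gordon equations, J. Differential Geom. 115 (2020), 27--109.

\bibitem{Wy} M. Wyman, Static spherically symmetric scalar fields in general relativity, Phys. Rev. D 24 (1981), 839--841.

\bibitem{Yu} X. Yu, A construction of Cauchy data for trapped surface formation in the massive Einstein--Klein--Gordon system, arXiv:2611.14315.

\end{thebibliography}

\end{document}
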